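\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,booktabs,tabularx,enumitem}
\usepackage{algorithm,algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\argmin}{arg\,min}
\newcommand{\pstep}[1]{\par\smallskip\noindent\emph{#1.}\enspace}

\title{Optimal Convex Optimization\\ with an Unknown Smoothness Matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a quadratic, conjugate gradients profit from decaying Hessian eigenvalues without being told what they are.
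We show that first-order methods can do the same on general convex functions, and we determine the cost for every spectrum.
Suppose that the curvature of $f$ is bounded by an unknown matrix $H$ with eigenvalues $\lambda_1\ge\dots\ge\lambda_d$, and that a minimizer lies within distance $R$ of the initial point.
We give a deterministic method that reaches accuracy $\eps$ with $O(1+N)$ queries, where
\[
 N=\sum_{i=1}^d\log_+\frac{\lambda_iR^2}{i^2\eps}.
\]
Every deterministic method needs $\Omega(N)-O(1)$ queries, even if it is given $H$.
In particular, $O(1+(R^2\tr H/\eps)^{1/3})$ queries suffice in any dimension, without any continuity of the Hessian.
The method builds on the normalized subspace method of Richt\'arik and Mahran~\cite{rm}, in which a search removes the need for gradient magnitudes.
We show that it also removes the need to know the norm in which $f$ is smooth.
\end{abstract}

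\section{Introduction}

Our subject is the number of first-order queries needed to solve $\min_{x\in\R^d}f(x)$ when the curvature of $f$ is large in some directions and small in the others.
The function class is the following.

\begin{assumption}\label{ass}
The function $f:\R^d\to\R$ is convex and differentiable, and it has a minimizer $x^\star$ with $\norm{x^0-x^\star}\le R$.
For some symmetric matrix $H$ with eigenvalues $\lambda_1\ge\dots\ge\lambda_d\ge0$,
\begin{equation}\label{eq:smooth}
 f(v)\le f(u)+\ip{\nabla f(u)}{v-u}+\tfrac12\ip{v-u}{H(v-u)}\qquad\text{for all }u,v\in\R^d.
\end{equation}
\end{assumption}

Matrix smoothness~\eqref{eq:smooth} is a standard refinement of $L$-smoothness~\cite{safaryan}.
For example, logistic regression on data $a_1,\dots,a_n$ satisfies it with $H=\frac1{4n}\sum_ia_ia_i^T$.
If the data have unit norm, this matrix has trace $1/4$ in every dimension.

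\paragraph{Target accuracy.}
We seek an \emph{$\eps$-optimal} point, that is, a point $x$ with $f(x)-f^\star\le\eps$.
All our bounds are expressed through
\begin{equation}\label{eq:N}
 N\coloneqq\sum_{i=1}^d\log_+\frac{\lambda_iR^2}{i^2\eps},\qquad \log_+t\coloneqq\log\max\{1,t\}.
\end{equation}
Since $\sum_{i\ge1}\log_+(b/i)\le\int_0^b\log(b/s)\,ds=b$ for $b>0$, we have, for $0\le k<d$ and $\beta\ge0$,
\begin{align}
 N&\le k\log_+(\lambda_1R^2/\eps)+2\sqrt{\lambda_{k+1}R^2/\eps},\label{eq:outliers}\\
 N&\le(2+\beta)(LR^2/\eps)^{1/(2+\beta)}\quad\text{if }\lambda_i\le Li^{-\beta}\text{ for all }i,\label{eq:decay}\\
 N&\le3(R^2\tr H/\eps)^{1/3}.\label{eq:trace}
\end{align}
The third bound is the second one with $\beta=1$, because $\lambda_i\le\tr H/i$.

\paragraph{Notation.}
The norm $\norm\cdot$ is Euclidean, and $f^\star=f(x^\star)$.
At an iterate $x^k$, the gap is $\Delta_k=f(x^k)-f^\star$ and the gradient is $g_k$.
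We write $\gamma$ for the Gaussian measure with mean $x^0$ and covariance $\sigma^2I$, where $\sigma$ is set by each algorithm.
The centroid of a density is its mean after normalization.
Constants in $O(\cdot)$, $\Omega(\cdot)$, and $\Theta(\cdot)$ are universal.

\paragraph{Oracle model.}
A query at $x$ returns $f(x)$ and $\nabla f(x)$.
Our methods have no access to $H$, to products with $H$, or to second derivatives.
As usual in oracle complexity~\cite{ny}, we count queries and do not charge for computations on the replies.

\paragraph{Adapting to the spectrum is not immediate.}
For a quadratic with Hessian $H$, conjugate gradients need $O(1+k+\sqrt{\lambda_{k+1}R^2/\eps})$ iterations, simultaneously for all $k$~\cite{axelsson}.
For general convex functions, the guarantee of accelerated gradient descent~\cite{nesterov83} involves $\lambda_1$ alone.
Two obstacles separate these results.
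First, the analysis of conjugate gradients places roots of a polynomial at the large eigenvalues, which requires a constant Hessian.
Under~\eqref{eq:smooth}, the Hessian may jump, and its value at one point says nothing about its value nearby.
Second, learning $H$ would not be enough.
Preconditioning with $H$ replaces $\lambda_1R^2$ by $\ip{x^0-x^\star}{H(x^0-x^\star)}$, which can be just as large.
One can instead use cutting planes in the top $k$ eigendirections and acceleration in the rest, but nesting the two methods multiplies their costs~\cite{gladin}.

\paragraph{Contributions.}
We determine the deterministic query complexity under Assumption~\ref{ass}, for every spectrum, up to universal constants.
\begin{enumerate}[leftmargin=*]
\item \emph{An exact normalized centroid method} (Section~\ref{sec:exact}).
Each iteration uses one gradient direction and one exact search on a segment.
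The method finds an $\eps$-optimal point in $128(N+1)$ iterations.
\item \emph{A search-free method} (Section~\ref{sec:free}).
We replace the search by a single query and obtain $O(1+N)$ queries in total.
The analysis tolerates a slack in~\eqref{eq:smooth}, so it also covers some nonsmooth problems (Corollary~\ref{cor:glm}).
\item \emph{A matching lower bound} (Theorem~\ref{thm:lower}).
Every deterministic method needs $N/900-1$ queries, even when $H$ is known.
\end{enumerate}
By~\eqref{eq:outliers}, the conjugate gradient bound therefore extends to all convex functions at the price of a logarithm per outlying eigenvalue.
The lower bound shows that such a price must be paid.

\paragraph{Related work.}
The closest earlier results are those of Liu et al.~\cite{liu}.
They obtain gradient complexities governed by eigenvalue decay, including the optimal exponent $1/3$ for quadratics of bounded trace.
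Their extension beyond quadratics assumes a Lipschitz Hessian.
Spectral preconditioning~\cite{dsj} and accelerated quasi-Newton methods~\cite{jiang} also use such regularity.
Doikov and Rodomanov~\cite{dr} remove the effect of the top eigenvalues using products with a given curvature matrix.
Kelner et al.~\cite{kelner} treat sums of well-conditioned functions on unknown orthogonal subspaces.
For bilinear games, Karmarkar, O'Carroll, and Sidford~\cite{kos} save matrix-vector products by learning large singular directions.
With an unknown smoothness matrix and function values only, a recent bound in~\cite{longtails} depends on the trace but keeps the exponent $1/2$.
If $H$ is given, our problem is one in which distance and smoothness are measured in different norms, a setting raised by Guzm\'an~\cite{guzman} and recently studied by Loginov et al.~\cite{loginov}.
Here, one of the two norms is hidden from the method.
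We know of no earlier method that is not given $H$ and attains any of~\eqref{eq:outliers}--\eqref{eq:trace} under Assumption~\ref{ass} alone, apart from the classical case without decay.
Table~\ref{tab} collects the main bounds.

\begin{table}[t]
\centering\small
\caption{Queries needed for accuracy $\eps$ under Assumption~\ref{ass}. Additive constants are omitted.}\label{tab}
\renewcommand{\arraystretch}{1.25}
\begin{tabularx}{\textwidth}{@{}llX@{}}
\toprule
\textbf{Method}&\textbf{Queries}&\textbf{Notes}\\
\midrule
Accelerated gradient~\cite{nesterov83}&$O(\sqrt{\lambda_1R^2/\eps})$&\\
Center of gravity~\cite{levin,newman}&$O(d\log_+(\lambda_1R^2/\eps))$&\\
Conjugate gradients~\cite{axelsson}&$O(\min_k\{k+\sqrt{\lambda_{k+1}R^2/\eps}\})$&Quadratics only.\\
This paper, Theorem~\ref{thm:free}&$\boldsymbol{O(N)}$&$H$ unknown.\\
\midrule
Lower bound, Theorem~\ref{thm:lower}&$\boldsymbol{\Omega(N)}$&Deterministic methods; $H$ known.\\
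\bottomrule
\end{tabularx}
\end{table}

\section{Exact normalized centroid method}\label{sec:exact}

Our first method has access to gradient directions and to exact minimizers on segments.
It remembers past directions as a polyhedron $\Omega_k$ that contains $x^\star$.
The anchor $z^k$ is the centroid of $\gamma$ restricted to $\Omega_k$.
The iterate $x^k$ minimizes $f$ between the previous iterate and the anchor, and its gradient direction supplies the next cut.
The details are in Algorithm~\ref{alg:exact}.

\begin{algorithm}[ht]
\caption{Exact normalized centroid method}\label{alg:exact}
\begin{algorithmic}[1]
\Require $x^0$, $R$, horizon $K$; gradient directions and exact segment minima.
\State $\sigma^2=4R^2/K$, \ $\Omega_0=\R^d$, \ $z^0=x^0$.
\For{$k=0,\dots,K-1$}
\State If $g_k=0$, \Return $x^k$. Otherwise, set $n^k=g_k/\norm{g_k}$.
\State $\Omega_{k+1}=\Omega_k\cap\{u:\ip{n^k}{u-z^k}\le0\}$.
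\State Let $z^{k+1}$ be the centroid of $\gamma$ restricted to $\Omega_{k+1}$.
\State $x^{k+1}\in\argmin\{f(x):x\in[x^k,z^{k+1}]\}$.
\EndFor
\State \Return $x^K$.
\end{algorithmic}
\end{algorithm}

We use Gr\"unbaum's inequality in its log-concave form~\cite[Lemma~5.12]{lv}: \emph{every halfspace that contains the centroid of a log-concave probability density has probability at least $1/e$.}
Applied to both sides of each cut, it gives $e^{-k}\le\gamma(\Omega_k)\le(1-1/e)^k$.
In particular, all anchors exist.

\begin{theorem}[Exact normalized centroid method]\label{thm:exact}
Under Assumption~\ref{ass}, the output of Algorithm~\ref{alg:exact} is $\eps$-optimal whenever $K\ge128(N+1)$.
\end{theorem}

The algorithm depends on neither $H$ nor $\eps$, so the theorem applies to all valid choices of both at once.
For the analysis only, we set
\begin{equation}\label{eq:bar}
 J=2N+2,\qquad \bar\lambda=J^2\eps/R^2,\qquad \norm g_*^2=\ip g{\bar H^{-1}g},
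\end{equation}
where $\bar H\succeq H$ is obtained from $H$ by replacing each eigenvalue $\lambda_i$ with $\max\{\lambda_i,\bar\lambda\}$.
The next four lemmas are proved in Appendix~\ref{app:lemmas}.

\begin{lemma}[Cost of the spectrum]\label{lem:spectrum}
We have $\det(\bar H/\bar\lambda)\le e^N$.
\end{lemma}

\begin{lemma}[Co-coercivity]\label{lem:coco}
Let $u,p\in\R^d$ and $\delta\ge0$ satisfy
$f(v)\le f(u)+\ip p{v-u}+\frac12\ip{v-u}{H(v-u)}+\delta$ for all $v$.
If $\ell\le f$ is an affine function with gradient $q$, then $\norm{p-q}_*^2\le2(f(u)-\ell(u)+\delta)$.
\end{lemma}

\begin{lemma}[Gaussian mass of slabs]\label{lem:slab}
For finitely many vectors $w_k$, let $S=\{u:|\ip{w_k}u|\le1\text{ for all }k\}$. Then
\[
 -2\log\gamma(x^\star+S)\le\frac{R^2}{\sigma^2}+\log\det\Bigl(I+\frac{\pi\sigma^2}2\sum_kw_kw_k^T\Bigr).
\]
\end{lemma}

\begin{lemma}[Slowly varying vectors]\label{lem:det}
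Let $\alpha,V>0$, $w_{-1}=0$, and $\sum_{k=0}^{K-1}\norm{w_k-w_{k-1}}_*^2\le V$. Then
\[
 \log\det\Bigl(\bar H/\bar\lambda+\alpha\sum_{k=0}^{K-1}w_kw_k^T\Bigr)\le N+3\bigl(K^2\alpha\bar\lambda V\bigr)^{1/3}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
An early return gives a minimizer.
Otherwise, suppose that $\Delta_K>\eps$.
Each search includes the previous iterate, so $\Delta_0\ge\dots\ge\Delta_K>\eps$.
Set $w_k=g_k/\Delta_k$.

\pstep{Optimality of the search}
Since $x^k$ minimizes $f$ on $[x^{k-1},z^k]$,
\begin{equation}\label{eq:search}
 \ip{g_k}{z^k-x^k}\ge0,\qquad\ip{g_k}{x^{k-1}-x^k}\ge0\qquad(k\ge1).
\end{equation}
The first inequality also holds for $k=0$.

\pstep{Depth of the cuts}
Convexity and the first inequality in~\eqref{eq:search} give
$\ip{g_k}{x^\star-z^k}\le\ip{g_k}{x^\star-x^k}\le-\Delta_k$.
Hence $x^\star+S\subseteq\Omega_K$, where $S=\{u:|\ip{w_k}u|\le1\text{ for }0\le k<K\}$.

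\pstep{Variation of the normalized gradients}
Lemma~\ref{lem:coco} with $\ell\equiv f^\star$ gives $\norm{g_k}_*^2\le2\Delta_k$.
For $k\ge1$, put $D=\Delta_{k-1}-\Delta_k$.
Apply the lemma at $u=x^{k-1}$, with $\ell$ the tangent at $x^k$.
By the second inequality in~\eqref{eq:search}, $f(u)-\ell(u)\le D$, so $\norm{g_k-g_{k-1}}_*^2\le2D$.
From the identity
\begin{equation}\label{eq:identity}
 w_k-w_{k-1}=\frac{g_k-g_{k-1}}{\Delta_{k-1}}+\frac{D\,g_k}{\Delta_{k-1}\Delta_k}
\end{equation}
we obtain
\[
 \norm{w_k-w_{k-1}}_*^2\le\frac{4D}{\Delta_{k-1}^2}+\frac{4D^2}{\Delta_{k-1}^2\Delta_k}
 =4\Bigl(\frac1{\Delta_k}-\frac1{\Delta_{k-1}}\Bigr).
\]
As $\norm{w_0}_*^2\le2/\Delta_0$, the sum telescopes, and Lemma~\ref{lem:det} applies with $V=4/\eps$.

\pstep{Conclusion}
We have $\gamma(x^\star+S)\le(1-1/e)^K$ and $-2\log(1-1/e)>11/12$.
Combine Lemmas~\ref{lem:slab} and~\ref{lem:det}, using $I\preceq\bar H/\bar\lambda$ and $\alpha=2\pi R^2/K$:
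\[
 \frac{11K}{12}\le\frac K4+N+3(8\pi KJ^2)^{1/3}\le\frac K4+N+9(KJ^2)^{1/3}.
\]
Since $K\ge64J$, the right-hand side is at most $(\frac14+\frac1{128}+\frac9{16})K<\frac{11}{12}K$, a contradiction.
\end{proof}

\paragraph{Relation to existing methods.}
The template is the normalized subspace method of Richt\'arik and Mahran~\cite[Section~2]{rm}, which descends from Nemirovski's method~\cite{nemirovski}.
We take two ideas from it.
A search relates each gradient to the anchor, so that only its direction has to be remembered.
And decreases divided by products of consecutive gaps telescope across all scales of the error.
As in~\cite{rm}, the iterates are unchanged if $f$ is composed with a differentiable function of positive derivative.

Two parts of that method are tied to the Euclidean norm: the steepest-descent step and the sum of unit gradients.
We drop the first, because the search already controls $g_k-g_{k-1}$ in the dual norm of \emph{every} valid $H$.
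We replace the second by a centroid, whose progress is measured by a determinant.
Gradient differences play a similar role in optimistic accelerated methods~\cite{joulani}.
Searching toward the center of a localization set was proposed by Bubeck and Lee~\cite{bl}, with guarantees in terms of the dimension and the condition number.
Centroids of log-concave posteriors appear in learning theory~\cite{gnt}.
The proof of Lemma~\ref{lem:slab} is Vaaler's comparison argument~\cite{vaaler}.

\section{Search-free method}\label{sec:free}

An exact search is not a first-order query, and bisection would add a logarithmic factor.
We now remove the search.
Section~\ref{sec:relaxed} isolates what the proof needs, and Section~\ref{sec:method} supplies it with one query per iteration.

We also weaken the smoothness assumption, in the manner of~\cite{dgn}.
The function $f$ is convex, it has a minimizer $x^\star$ with $\norm{x^0-x^\star}\le R$, and the oracle returns a subgradient $g(u)$ such that
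\begin{equation}\label{eq:slack}
 f(v)\le f(u)+\ip{g(u)}{v-u}+\tfrac12\ip{v-u}{H(v-u)}+\delta\qquad\text{for all }u,v.
\end{equation}
We write $g_k=g(x^k)$.
Assumption~\ref{ass} is the case $\delta=0$.

\subsection{Gaussian mass under relaxed conditions}\label{sec:relaxed}

In the proof of Theorem~\ref{thm:exact}, the cuts were made with the gradients at the iterates, and each had depth $\Delta_k$.
The next theorem lets a cut use another vector $h_k$, provided that its depth $M_k$ is large compared with the discrepancy.

\begin{theorem}[Relaxed conditions]\label{thm:relaxed}
Let $K\ge10^6(N+1)$, $\sigma^2=50R^2/K$, and $\Delta_0\ge\dots\ge\Delta_{K-1}>\eps$.
Let $\mathcal C\subseteq\{0,\dots,K-1\}$, and suppose that vectors $g_k,h_k$ and numbers $M_k$ satisfy
\begin{subequations}
\begin{align}
 \norm{g_k}_*^2&\le4\Delta_k&&(0\le k<K),\label{eq:size}\\
 \norm{g_k-g_{k-1}}_*^2&\le8(\Delta_{k-1}-\Delta_k)+2\eps/K&&(1\le k<K),\label{eq:variation}\\
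 M_k\ge\Delta_k/2\ \text{ and }\ \norm{h_k-g_k}_*^2&\le808M_k^2/(K\eps)&&(k\in\mathcal C).\label{eq:depth}
\end{align}
\end{subequations}
Then $S=\{u:|\ip{h_k}u|\le M_k\text{ for all }k\in\mathcal C\}$ satisfies $\gamma(x^\star+S)\ge e^{-K/60}$.
\end{theorem}

The proof is in Appendix~\ref{app:free}.

\subsection{The method}\label{sec:method}

Instead of searching the segment from $x^k$ to $z^k$, we query it at one fraction $\tau_k$.
A suitable fraction is of order $\min\{1,\Delta_k/(K\eps)\}$, but $\Delta_k$ is unknown.
We therefore localize the pair $(x^\star,f^\star)$ in $\R^d\times\R$.
Let $\varphi$ be the density of $\gamma$, and define
\begin{equation}\label{eq:density}
 \pi_k(u,t)=\varphi(u)\,W(f(x^k)-t)\,\mathbf 1_{\Omega_k}(u,t),\qquad
 W(s)=\begin{cases}se^{-a/s},&s>0,\\0,&s\le0,\end{cases}
\end{equation}
with a parameter $a>0$.
The weight $W$ is nondecreasing and log-concave, so $\pi_k$ is log-concave.
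Its centroid provides both an anchor and an estimate $s_k$ of the gap.
Algorithm~\ref{alg:free} then either moves to the trial point or makes a cut, like the serious and null steps of bundle methods~\cite{lnn}.
The weight is chosen so that both outcomes remove a constant fraction of the mass.

\begin{algorithm}[ht]
\caption{Search-free centroid method}\label{alg:free}
\begin{algorithmic}[1]
\Require $x^0$, $R$, $\eps$, horizon $K$; first-order oracle.
\State Query $x^0$ and set $U=R\norm{g_0}$. If $U\le\eps$, \Return $x^0$.
\State $\sigma^2=50R^2/K$, \ $a=K\eps/200$, \ $\Omega_0=\R^d\times[f(x^0)-U,\infty)$.
\For{$k=0,\dots,K-1$}
\State If $\int\pi_k=0$, \Return $x^k$. Otherwise, let $(z^k,t_k)$ be the centroid of $\pi_k$.
\State $s_k=f(x^k)-t_k$, \ $\tau_k=s_k/(2(a+s_k))$. \Comment{Estimated gap and fraction}
\State Query $p^k=x^k+\tau_k(z^k-x^k)$, and set $h_k=g(p^k)$.
\State $D_k=f(x^k)-f(p^k)$, \ $B_k=D_k-\ip{h_k}{x^k-p^k}$.
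\If{$4D_k\ge B_k+\tau_ks_k$} \Comment{Move}
\State $x^{k+1}=p^k$, \ $\Omega_{k+1}=\Omega_k$.
\Else \Comment{Cut}
\State $x^{k+1}=x^k$, \ $\Omega_{k+1}=\Omega_k\cap\{(u,t):\ip{h_k}{u-z^k}\le\frac12(t-t_k)\}$.
\EndIf
\EndFor
\State \Return $x^K$.
\end{algorithmic}
\end{algorithm}

\begin{theorem}[Search-free method]\label{thm:free}
Let~\eqref{eq:slack} hold, let $K\ge10^6(N+1)$, and let $\delta\le\eps/K$.
Then Algorithm~\ref{alg:free} returns an $\eps$-optimal point after at most $K+1$ queries.
\end{theorem}

\begin{proof}[Proof sketch]
Every iteration multiplies $\int\pi_k$ by at most $e^{-1/25}$.
For a cut, this is Gr\"unbaum's inequality.
For a move, the weight drops by a constant factor on the halfspace $t\ge t_k$.
On the other hand, the acceptance test implies~\eqref{eq:variation} at a move and~\eqref{eq:depth} at a cut.
If the gap stayed above $\eps$, Theorem~\ref{thm:relaxed} would leave more mass near $(x^\star,f^\star)$ than the contraction allows.
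Appendix~\ref{app:free} gives the complete argument.
\end{proof}

The horizon need not be known.
Under Assumption~\ref{ass}, run the algorithm with $K=1,2,4,\dots$ and keep the best output.
That point is $\eps$-optimal after $O(1+N)$ queries, although the method does not certify this.

\paragraph{Optimality.}
The dependence on the spectrum in Theorem~\ref{thm:free} cannot be improved.

\begin{theorem}[Lower bound]\label{thm:lower}
Fix $H$, $x^0$, $R$, and $\eps$.
Suppose that a deterministic method makes at most $T$ first-order queries and returns an $\eps$-optimal point for every $f$ satisfying Assumption~\ref{ass} with these data.
Then $T\ge N/900-1$.
\end{theorem}

The proof, in Appendix~\ref{app:lower}, combines the coordinate bisection of Nemirovsky and Yudin~\cite{ny} with local smoothing as in~\cite{gn}.
Each eigendirection is bisected a number of times that depends on its eigenvalue.

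Counting the output as a query, the deterministic complexity is thus $\Theta(1+N)$, whether or not $H$ is known.
The exponent in~\eqref{eq:trace} is also sharp.
Indeed, for a given trace $\theta$ and $j=\lfloor(R^2\theta/(e\eps))^{1/3}\rfloor\ge1$, a matrix with $j$ eigenvalues equal to $\theta/j$ has $N\ge j$.

\paragraph{Linear models.}
In the next result, the method sees only values and subgradients of $f$, and has no access to the data or the individual losses.

\begin{corollary}\label{cor:glm}
Let $f(x)=\frac1n\sum_{i=1}^n\phi_i(\ip{a_i}x)$ with convex $\phi_i$ and $\frac1n\sum_i\norm{a_i}^2\le M^2$.
Suppose that $f$ has a minimizer within distance $R$ of $x^0$.
With a suitable horizon, Algorithm~\ref{alg:free} finds an $\eps$-optimal point using
\begin{enumerate}[label=(\roman*),nosep]
\item $O(1+(M^2R^2/\eps)^{1/3})$ queries if every $\phi_i'$ is $1$-Lipschitz;
\item $O(1+MR/\eps)$ queries if every $\phi_i$ is $1$-Lipschitz.
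\end{enumerate}
\end{corollary}

\begin{proof}
Let $\Sigma=\frac1n\sum_ia_ia_i^T$, so that $\tr\Sigma\le M^2$.
For (i), use $H=\Sigma$ and~\eqref{eq:trace}.
For (ii), every subgradient of $f$ at $u$ has the form $\frac1n\sum_ic_ia_i$ with $c_i\in\partial\phi_i(\ip{a_i}u)$.
For $c\in\partial\phi_i(t)$, we have $\phi_i(t+r)-\phi_i(t)-cr\le2|r|\le r^2/\delta+\delta$.
Thus~\eqref{eq:slack} holds with $H=2\Sigma/\delta$ for every $\delta>0$.
With $\delta=\eps/K$, \eqref{eq:trace} gives $N\le3(2KM^2R^2/\eps^2)^{1/3}$.
The condition $K\ge10^6(N+1)$ then holds once $K$ exceeds a universal multiple of $1+MR/\eps$.
\end{proof}

\paragraph{Discussion.}
Our results concern queries only.
The Gaussian factorizes over the span of the cut normals and its orthogonal complement, so each centroid is an integral in dimension at most $K+1$, however large $d$ is.
We assume that these integrals are computed exactly, and we have not optimized the constants.
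If $f$ is also $\mu$-strongly convex, a gap of at most $G$ allows $R^2=2G/\mu$.
Restarting then halves the bound on the gap every $O(1+\sum_i\log_+(4\lambda_i/(i^2\mu)))$ queries, given $\mu$, an initial bound $G$, and an estimate of this sum.

\section{Conclusion}

Adaptivity to the spectrum does not depend on the objective being quadratic.
A single unknown matrix that bounds the curvature is enough, and the resulting deterministic complexity is $\Theta(1+N)$ for every spectrum.
The reason is that a search toward the anchor makes the gap-normalized gradients vary slowly in all valid norms at once, while a centroid cut needs only their directions.
We have not proved a lower bound for randomized methods.
It is also open whether the same query bound can be achieved with the low iteration cost of conjugate gradients, or without knowing $R$.

\begin{thebibliography}{99}\small
\bibitem{axelsson} O.~Axelsson and G.~Lindskog. On the rate of convergence of the preconditioned conjugate gradient method. \emph{Numerische Mathematik}, 48:499--523, 1986.
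\bibitem{bl} S.~Bubeck and Y.~T. Lee. Black-box optimization with a politician. In \emph{ICML}, 2016.
\bibitem{dgn} O.~Devolder, F.~Glineur, and Yu.~Nesterov. First-order methods of smooth convex optimization with inexact oracle. \emph{Mathematical Programming}, 146:37--75, 2014.
\bibitem{dr} N.~Doikov and A.~Rodomanov. Polynomial preconditioning for gradient methods. In \emph{ICML}, 2023.
\bibitem{dsj} N.~Doikov, S.~U. Stich, and M.~Jaggi. Spectral preconditioning for gradient methods on graded non-convex functions. In \emph{ICML}, 2024.
\bibitem{gnt} R.~Gilad-Bachrach, A.~Navot, and N.~Tishby. Bayes and Tukey meet at the center point. In \emph{COLT}, 2004.
\bibitem{gladin} E.~Gladin, A.~Sadiev, A.~Gasnikov, P.~Dvurechensky, A.~Beznosikov, and M.~Alkousa. Solving smooth min-min and min-max problems by mixed oracle algorithms. In \emph{MOTOR}, 2021.
\bibitem{guzman} C.~Guzm\'an. Open problem: The oracle complexity of smooth convex optimization in nonstandard settings. In \emph{COLT}, 2015.
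\bibitem{gn} C.~Guzm\'an and A.~Nemirovski. On lower complexity bounds for large-scale smooth convex optimization. \emph{Journal of Complexity}, 31(1):1--14, 2015.
\bibitem{jiang} R.~Jiang and A.~Mokhtari. Accelerated quasi-Newton proximal extragradient: Faster rate for smooth convex optimization. In \emph{NeurIPS}, 2023.
\bibitem{joulani} P.~Joulani, A.~Raj, A.~Gy\"orgy, and C.~Szepesv\'ari. A simpler approach to accelerated optimization: Iterative averaging meets optimism. In \emph{ICML}, 2020.
\bibitem{kos} I.~Karmarkar, L.~O'Carroll, and A.~Sidford. Solving zero-sum games with fewer matrix-vector products. In \emph{FOCS}, 2025.
\bibitem{kelner} J.~Kelner, A.~Marsden, V.~Sharan, A.~Sidford, G.~Valiant, and H.~Yuan. Big-step-little-step: Efficient gradient methods for objectives with multiple scales. In \emph{COLT}, 2022.
\bibitem{lnn} C.~Lemar\'echal, A.~Nemirovskii, and Yu.~Nesterov. New variants of bundle methods. \emph{Mathematical Programming}, 69:111--147, 1995.
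\bibitem{levin} A.~Yu. Levin. On an algorithm for the minimization of convex functions. \emph{Soviet Mathematics Doklady}, 6:286--290, 1965.
\bibitem{liu} Y.~Liu, H.~Zhao, Y.~Xu, P.~Yue, and C.~Fang. Accelerated gradient algorithms with adaptive subspace search for instance-faster optimization, 2023. arXiv:2312.03218.
\bibitem{loginov} T.~Loginov, A.~Gasnikov, Yu.~Dorn, A.~Shestakov, N.~Tupitsa, O.~Osmanov, and D.~Dvinskikh. The complexity of convex optimization with mismatched geometry, 2026. arXiv:2609.32910.
\bibitem{lv} L.~Lov\'asz and S.~Vempala. The geometry of logconcave functions and sampling algorithms. \emph{Random Structures \& Algorithms}, 30(3):307--358, 2007.
\bibitem{nemirovski} A.~Nemirovski. Orth-method for smooth convex optimization. \emph{Izvestiya AN SSSR, Tekhnicheskaya Kibernetika}, (2), 1982. In Russian.
\bibitem{ny} A.~S. Nemirovsky and D.~B. Yudin. \emph{Problem Complexity and Method Efficiency in Optimization}. Wiley, 1983.
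\bibitem{nesterov83} Yu.~Nesterov. A method of solving a convex programming problem with convergence rate $O(1/k^2)$. \emph{Doklady AN SSSR}, 269(3):543--547, 1983.
\bibitem{newman} D.~J. Newman. Location of the maximum on unimodal surfaces. \emph{Journal of the ACM}, 12(3):395--398, 1965.
\bibitem{prekopa} A.~Pr\'ekopa. On logarithmic concave measures and functions. \emph{Acta Scientiarum Mathematicarum}, 34:335--343, 1973.
\bibitem{rm} P.~Richt\'arik and A.~Mahran. Near-optimal smooth convex optimization with a comparison oracle, 2026. arXiv:2611.29533.
\bibitem{safaryan} M.~Safaryan, F.~Hanzely, and P.~Richt\'arik. Smoothness matrices beat smoothness constants: Better communication compression techniques for distributed optimization. In \emph{NeurIPS}, 2021.
\bibitem{longtails} A.~Tyurin, Q.~Pham, V.~Khrulkov, and I.~Oseledets. LongTails: Automated research in optimization, 2026. arXiv:2611.13872.
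\bibitem{vaaler} J.~D. Vaaler. A geometric inequality with applications to linear forms. \emph{Pacific Journal of Mathematics}, 83(2):543--553, 1979.
\end{thebibliography}

\appendix
\section{Proofs of the lemmas in Section~\ref{sec:exact}}\label{app:lemmas}

We use that the determinant is monotone on positive semidefinite matrices, and that
\begin{equation}\label{eq:logdet}
 \log\det(X+Y)\le\log\det X+\tr(X^{-1}Y)\qquad\text{for }X\succ0,\ Y\succeq0.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:spectrum}]
Let $j$ be the number of eigenvalues of $H$ that exceed $\bar\lambda$.
Suppose that $j>J$, and put $j'=\lfloor N\rfloor+1\le J/2$.
Each of the first $j'$ terms of~\eqref{eq:N} then exceeds $\log4>1$, so $N>j'>N$, which is impossible.
Hence $j\le J$, and
\[
 \log\det(\bar H/\bar\lambda)=\sum_{i\le j}\log\frac{\lambda_iR^2}{J^2\eps}\le\sum_{i\le j}\log\frac{\lambda_iR^2}{i^2\eps}\le N.\qedhere
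\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:coco}]
Take $v=u-\bar H^{-1}(p-q)$.
Since $H\preceq\bar H$,
\[
 \ell(u)+\ip q{v-u}=\ell(v)\le f(v)\le f(u)+\ip p{v-u}+\tfrac12\norm{p-q}_*^2+\delta.
\]
The claim follows from $\ip{q-p}{v-u}=\norm{p-q}_*^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:slab}]
\pstep{Removing the shift}
Let $\gamma_0$ be the centered Gaussian measure with covariance $\sigma^2I$, and let $b=x^\star-x^0$.
As $S=-S$,
\[
 \gamma(x^\star+S)=e^{-\norm b^2/(2\sigma^2)}\int_S\cosh(\ip bu/\sigma^2)\,d\gamma_0(u)\ge e^{-R^2/(2\sigma^2)}\gamma_0(S).
\]

\pstep{Replacing one slab}
Let $\psi$ be an even, log-concave, integrable function on $\R^d$, and let $w\ne0$.
Marginals of log-concave functions are log-concave~\cite{prekopa}.
The density $q$ of $\ip wu$ under $\psi(u)\,du$ is therefore even and log-concave, and so it is nonincreasing in $|t|$.
The function $\chi(t)=\mathbf1_{[-1,1]}(t)-e^{-\pi t^2/4}$ has integral zero.
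It is nonnegative on $[-1,1]$ and negative elsewhere.
Hence $\int\chi q=\int\chi\,(q-q(1))\ge0$, that is,
\[
 \int\psi(u)\,\mathbf1\{|\ip wu|\le1\}\,du\ge\int\psi(u)\,e^{-\pi\ip wu^2/4}\,du.
\]
This also holds for $w=0$.

\pstep{Conclusion}
Apply this inequality to the slabs one at a time.
At each stage, the product of the remaining factors is even and log-concave.
We obtain
\[
 \gamma_0(S)\ge\int e^{-\frac\pi4\sum_k\ip{w_k}u^2}\,d\gamma_0(u)=\det\Bigl(I+\frac{\pi\sigma^2}2\sum_kw_kw_k^T\Bigr)^{-1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:det}]
Let $X$ be the $K\times d$ matrix with rows $\bar H^{-1/2}w_k$, and put $\beta=\alpha\bar\lambda$.
The determinant in the lemma equals $\det(\bar H/\bar\lambda)\det(I+\beta XX^T)$.
Lemma~\ref{lem:spectrum} bounds the first factor by $e^N$.

Let $E$ be the $K\times K$ matrix with $1$ on the diagonal, $-1$ on the subdiagonal, and zeros elsewhere.
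Then $\det E=1$, and $Y=EX$ satisfies $\tr(YY^T)\le V$.
For $s>0$, \eqref{eq:logdet} gives
\[
 \log\det(I+\beta XX^T)=\log\det(EE^T+\beta YY^T)\le\log\det(EE^T+s^2I)+\beta V/s^2.
\]
The matrix $E+E^T$ is diagonally dominant with positive diagonal, hence positive semidefinite.
Thus $EE^T+s^2I\preceq(E+sI)(E+sI)^T$, and the latter matrix has determinant $(1+s)^{2K}$.
So $\log\det(I+\beta XX^T)\le2sK+\beta V/s^2$.
Choosing $s=(\beta V/K)^{1/3}$ completes the proof.
\end{proof}

\section{Proofs of Theorems~\ref{thm:relaxed} and~\ref{thm:free}}\label{app:free}

In both theorems, $J\le2\cdot10^{-6}K$.

\begin{proof}[Proof of Theorem~\ref{thm:relaxed}]
\pstep{Variation}
Set $w_k=g_k/\Delta_k$.
For $k\ge1$ and $D=\Delta_{k-1}-\Delta_k$, the identity~\eqref{eq:identity} together with~\eqref{eq:size} and~\eqref{eq:variation} gives
\[
 \norm{w_k-w_{k-1}}_*^2\le\frac{16D+4\eps/K}{\Delta_{k-1}^2}+\frac{8D^2}{\Delta_{k-1}^2\Delta_k}
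 \le16\Bigl(\frac1{\Delta_k}-\frac1{\Delta_{k-1}}\Bigr)+\frac4{K\eps}.
\]
Since $\norm{w_0}_*^2\le4/\Delta_0$, Lemma~\ref{lem:det} applies with $V=20/\eps$.

\pstep{The cuts}
For $k\in\mathcal C$, write $h_k/M_k=(\Delta_k/M_k)w_k+e_k$, where $e_k=(h_k-g_k)/M_k$.
By~\eqref{eq:depth},
\[
 \sum_{k\in\mathcal C}\frac{h_kh_k^T}{M_k^2}\preceq8\sum_{k<K}w_kw_k^T+2\sum_{k\in\mathcal C}e_ke_k^T,
 \qquad\sum_{k\in\mathcal C}\norm{e_k}_*^2\le\frac{808}\eps.
\]

\pstep{Conclusion}
Let $\alpha=\pi\sigma^2/2$, so that $\alpha\bar\lambda\le80J^2\eps/K$.
Apply Lemma~\ref{lem:slab} to the vectors $h_k/M_k$.
Then use~\eqref{eq:logdet} with $X=\bar H/\bar\lambda+8\alpha\sum_kw_kw_k^T$ and $Y=2\alpha\sum_ke_ke_k^T$, and bound $\log\det X$ by Lemma~\ref{lem:det}.
Since $X^{-1}\preceq\bar\lambda\bar H^{-1}$, this yields
\[
 -2\log\gamma(x^\star+S)\le\frac K{50}+N+3(12800KJ^2)^{1/3}+\frac{129280J^2}K.
\]
We have $3\cdot12800^{1/3}<71$ and $(J/K)^{2/3}<1.6\cdot10^{-4}$.
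The last three terms therefore sum to less than $0.012K$, and the right-hand side is less than $K/30$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
By convexity, $\Delta_0\le U$, so the return in the first line is correct.
Let $U>\eps$.
The density $\pi_k$ is supported on $f(x^0)-U\le t<f(x^k)$.
Whenever its mass $\mu_k=\int\pi_k$ is positive, its centroid exists, $s_k>0$, and $0<\tau_k<1/2$.
Convexity gives $B_k\ge0$, so every move has $D_k>0$, and the gaps are nonincreasing.
Suppose, for a contradiction, that the returned point has gap larger than $\eps$.
Then so do all iterates.

\pstep{Depth of the cuts}
Let $\mathcal C$ be the set of iterations that make a cut, and let $k\in\mathcal C$.
Put $\ell(u)=f(p^k)+\ip{h_k}{u-p^k}$, so that $\ell(x^k)=f(x^k)-B_k$ and $\ell(p^k)=f(x^k)-D_k$.
Since $p^k=(1-\tau_k)x^k+\tau_kz^k$ and the test failed,
\[
 \ell(z^k)=f(x^k)+\frac{(1-\tau_k)B_k-D_k}{\tau_k}\ge f(x^k)+\frac{B_k}{4\tau_k}-\frac{s_k}4.
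\]
Also, $\ell(x^\star)\le f(x^k)-\Delta_k$, and $t-t_k\ge s_k-\Delta_k$ for $t\ge f^\star$.
For all such $t$,
\begin{equation}\label{eq:margin}
 \tfrac12(t-t_k)-\ip{h_k}{x^\star-z^k}\ge M_k\coloneqq\frac{\Delta_k}2+\frac{s_k}4+\frac{B_k}{4\tau_k}.
\end{equation}
Let $S$ be the set in Theorem~\ref{thm:relaxed}.
By~\eqref{eq:margin} and $f^\star\ge f(x^0)-U$, every $\Omega_k$ contains $(x^\star+S)\times[f^\star,f^\star+\eps/2]$.
On this set, $f(x^k)-t\ge\eps/2$.
Consequently,
\begin{equation}\label{eq:masslow}
 \mu_k\ge\frac\eps2\,W(\eps/2)\,\gamma(x^\star+S)=\frac{\eps^2}4e^{-K/100}\,\gamma(x^\star+S)>0.
\end{equation}
In particular, the algorithm performs all $K$ iterations.

\pstep{The relaxed conditions}
Lemma~\ref{lem:coco} with $\ell\equiv f^\star$ gives $\norm{g_k}_*^2\le2(\Delta_k+\delta)\le4\Delta_k$, which is~\eqref{eq:size}.
With the linearization at $p^k$, it gives
\begin{equation}\label{eq:hg}
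 \norm{h_k-g_k}_*^2\le2B_k+2\eps/K.
\end{equation}
After a move, $g_{k+1}=h_k$ and $B_k\le4D_k=4(\Delta_k-\Delta_{k+1})$.
After a cut, $g_{k+1}=g_k$.
Thus~\eqref{eq:variation} holds.
For $k\in\mathcal C$, the inequality $(x+y)^2\ge4xy$ gives $M_k^2\ge s_kB_k/(4\tau_k)\ge aB_k/2$.
Hence $2B_k\le800M_k^2/(K\eps)$.
Moreover, $M_k\ge\Delta_k/2\ge\eps/2$ gives $2\eps/K\le8M_k^2/(K\eps)$.
So~\eqref{eq:hg} implies~\eqref{eq:depth}, and Theorem~\ref{thm:relaxed} yields $\gamma(x^\star+S)\ge e^{-K/60}$.

\pstep{Contraction of the mass}
A cut passes through the centroid of $\pi_k$, so it gives $\mu_{k+1}\le(1-1/e)\mu_k$.
At a move, $\pi_{k+1}\le\pi_k$ everywhere.
On $(0,s_k]$, the derivative of $\log W$ is at least $(a+s_k)/s_k^2$, and the test gives $D_k\ge\tau_ks_k/4=s_k^2/(8(a+s_k))$.
Therefore $W(s-D_k)\le e^{-1/8}W(s)$ for all $s\le s_k$.
Equivalently, $\pi_{k+1}\le e^{-1/8}\pi_k$ on the halfspace $t\ge t_k$, which carries mass at least $\mu_k/e$.
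In both cases,
\[
 \mu_{k+1}\le\Bigl(1-\frac{1-e^{-1/8}}e\Bigr)\mu_k\le e^{-1/25}\mu_k.
\]
Since $\mu_0\le\int_0^Us\,ds$, we obtain $\mu_K\le e^{-K/25}U^2/2$.

\pstep{Conclusion}
Comparing this bound with~\eqref{eq:masslow} gives
\[
 \frac K{75}=\frac K{25}-\frac K{100}-\frac K{60}\le\log\frac{2U^2}{\eps^2}.
\]
By Lemma~\ref{lem:spectrum}, $\bar H\preceq e^N\bar\lambda I$.
Thus $U^2\le e^N\bar\lambda R^2\norm{g_0}_*^2\le4e^NJ^2\eps U$, that is, $U\le4e^NJ^2\eps$.
It follows that $K/75\le\log32+2N+4\log J\le6J$, which contradicts $J\le2\cdot10^{-6}K$.
\end{proof}

\section{Proof of Theorem~\ref{thm:lower}}\label{app:lower}

We may assume $N>0$.
Let $q_1,\dots,q_d$ be orthonormal eigenvectors of $H$, and fix an index $j$ with $\lambda_j>0$, to be chosen at the end.
The hard function is $f(x)=F(v)$, where $v\in\R^j$ has coordinates $v_i=\sqrt{\lambda_i}\ip{q_i}{x-x^0}$, and
\[
 F(v)=\min_{p\in\R^j}\Bigl\{\Phi(p)+\tfrac12\norm{v-p}^2\Bigr\}.
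\]
Here, $\Phi$ is a maximum of finitely many convex functions, which we call \emph{pieces}.
We use the standard properties of this Moreau envelope.
It is convex with $1$-Lipschitz gradient, so $f$ satisfies~\eqref{eq:smooth}.
It has the same minimizers and minimum value as $\Phi$.
Finally, $\nabla F(v)=v-p\in\partial\Phi(p)$, where $p$ is the unique minimizer above, called the proximal point of $v$.

\pstep{The adversary}
Let $\rho^2=128j\eps$, and let $m$ be the number of integers $n\ge0$ with $4j\,1024^n\rho^2\le\lambda_1R^2$.
For $1\le r\le m+1$, define
\[
 \rho_r=32^{m-r}\rho,\qquad G_r=\frac{\rho_r}{32j},\qquad I_r=\{i\le j:4j\rho_r^2\le\lambda_iR^2\}.
\]
The adversary plays rounds $r=1,\dots,m$, starting from $c^1=0\in\R^j$ and $b_1=0$.
Round $r$ begins by adding the piece
\[
 \Gamma_r(p)=b_r+2G_r\bigl(\norm{p-c^r}_\infty-2\rho_r\bigr),
\]
and it lasts for $|I_r|$ queries.
At the $l$-th query $v$ of the round, the adversary picks an index $i\in I_r$ that maximizes $|v_i-c_i^r|$ among those not yet used in this round.
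It picks $s_i\in\{\pm1\}$ with $s_i(v_i-c_i^r)\ge0$ and adds the piece
\[
 \ell_{r,l}(p)=b_r+G_r\bigl(s_i(p_i-c_i^r)-4lG_r\bigr).
\]
It then replies according to the envelope of the maximum of all pieces added so far.
When the round ends, it sets
\[
 c^{r+1}=c^r-\rho_r\sum_{i\in I_r}s_ie_i,\qquad b_{r+1}=b_r-\tfrac12G_r\rho_r,
\]
where $e_i$ is the $i$-th coordinate vector.
After round $m$, it adds $\Gamma_{m+1}$, which completes $\Phi$.

\pstep{Earlier pieces}
Let $Q_r=\{p:\norm{p-c^r}_\infty\le4\rho_r\}$.
For $p\in Q_{r+1}$, we have $\norm{p-c^{r+1}}_\infty\le\rho_r/8$.
Hence $Q_{r+1}\subseteq Q_r$, and on $Q_{r+1}$,
\[
 \Gamma_r\le b_r-\tfrac74G_r\rho_r,\qquad
 \ell_{r,l}\le b_r-\tfrac78G_r\rho_r,\qquad
 \Gamma_{r+1}\ge b_r-\bigl(\tfrac12+\tfrac1{256}\bigr)G_r\rho_r.
\]
By induction, all pieces from rounds before $r$ are strictly smaller than $\Gamma_r$ on $Q_r$.

\pstep{Later pieces}
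Every piece of round $r$ is at most $\Lambda_r(p)\coloneqq b_r+2G_r\norm{p-c^r}_\infty$, and
\begin{equation}\label{eq:later}
 \Lambda_{r+1}(p)\le b_r-\tfrac7{16}G_r\rho_r+\tfrac1{16}G_r\norm{p-c^r}_\infty\le\Lambda_r(p).
\end{equation}
So $\Lambda_{r+1}$ bounds all pieces added after round $r$, including $\Gamma_{m+1}$.

\pstep{Consistency of the replies}
Consider the $l$-th query $v$ of round $r$.
Let $\Phi'$ be the maximum used for the reply, and let $p$ be the proximal point of $v$ for $\Phi'$.
We claim that
\begin{equation}\label{eq:claim}
 \Phi(p)=\Phi'(p)\ge b_r-\tfrac3{16}G_r\rho_r.
\end{equation}
If $p\notin Q_r$, then $\Gamma_r(p)\ge b_r+G_r\norm{p-c^r}_\infty$.
This value is at least $b_r$, and it bounds all $\ell_{r,l'}(p)$ and $\Lambda_{r+1}(p)$.
So~\eqref{eq:claim} holds.

If $p\in Q_r$, only pieces of round $r$ attain the maximum $\Phi'(p)$.
They are $2G_r$-Lipschitz in the Euclidean norm, so $\norm{v-p}\le2G_r$.
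Let $\beta=|v_i-c_i^r|$ for the index $i$ chosen at this query.
By the choice of $i$, for every $l'>l$,
\[
 \ell_{r,l'}(p)\le b_r+G_r\bigl(\beta+2G_r-4(l+1)G_r\bigr)=b_r+G_r(\beta-2G_r-4lG_r)\le\ell_{r,l}(p).
\]
Furthermore, $l\le j$ and~\eqref{eq:later} give
\[
 \ell_{r,l}(p)\ge b_r-6jG_r^2=b_r-\tfrac3{16}G_r\rho_r\ge\Lambda_{r+1}(p).
\]
This proves~\eqref{eq:claim}.
Since $\Phi\ge\Phi'$ with equality at $p$, the point $p$ is also the proximal point of $v$ for $\Phi$.
The reply therefore agrees with the final function $f$, in both value and gradient.

\pstep{Radius and gap}
On $Q_{m+1}$, we have $\Phi=\Gamma_{m+1}$.
Thus $c^{m+1}$ is a local, and hence global, minimizer of $\Phi$, and $f^\star\le b_{m+1}$.
The steps $\rho_r$ are geometric, so the definition of $I_r$ gives $|c_i^{m+1}|\le R\sqrt{\lambda_i/j}$.
The minimizer $x^\star=x^0+\sum_{i\le j}c_i^{m+1}q_i/\sqrt{\lambda_i}$ therefore lies within distance $R$ of $x^0$.
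By~\eqref{eq:claim}, every query $v$ of round $r$ satisfies
\[
 F(v)-f^\star\ge b_r-\tfrac3{16}G_r\rho_r-b_{r+1}=\tfrac5{16}G_r\rho_r\ge\frac{5\rho^2}{512j}=\frac54\,\eps.
\]

\pstep{Number of queries}
The adversary answers $T_j=\sum_{r\le m}|I_r|$ queries, and none of them is $\eps$-optimal.
If $T+1\le T_j$, we can treat the output of the method as one more query and complete the rounds with arbitrary queries.
The method then fails on $f$.
Hence $T\ge T_j$.
An index $i\le j$ belongs to one set $I_r$ for each $n\ge0$ with $1024^n\le\lambda_iR^2/(512j^2\eps)$.
Since $\log1024<7$,
\begin{equation}\label{eq:count}
 T\ge\frac17\sum_{i\le j}\log_+\frac{\lambda_iR^2}{512j^2\eps}.
\end{equation}

\pstep{Choice of $j$}
Let $j_0\ge1$ be the number of positive terms in~\eqref{eq:N}.
These are the first $j_0$ terms, and the terms are nonincreasing.
If $j_0<64$, take $j=1$.
The sum in~\eqref{eq:count} is then at least $N/63-\log512\ge N/128-7$.

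If $j_0\ge64$, take $j=\lfloor j_0/64\rfloor\ge j_0/128$.
For $i\le j_0$, the numbers $y_i=\log(\lambda_iR^2/(j_0^2\eps))$ are positive and nonincreasing.
From $j_0^{j_0}/j_0!\le e^{j_0}$, we get $N\le\sum_{i\le j_0}(y_i+2)$.
Since $j_0^2/(512j^2)\ge8>e^2$, the sum in~\eqref{eq:count} is at least
\[
 \sum_{i\le j}(y_i+2)\ge\frac j{j_0}\sum_{i\le j_0}(y_i+2)\ge\frac N{128}.
\]
In both cases, $T\ge N/896-1\ge N/900-1$.\qed

\end{document}
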